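\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ext}{\mathbb{E}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
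\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ree}{Re}

\title{Every tree is the boundary graph of a free-boundary minimal surface in the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The boundary curves of an embedded free-boundary minimal surface cut the unit sphere into regions, and the adjacency graph of these regions is a tree. Chu and Franz showed that inside the unit ball of $\R^3$ this tree and the genus determine the surface up to isotopy, and they asked which trees occur. We prove that every finite tree with at least one edge occurs, in every sufficiently large genus. So for a fixed number $b$ of boundary curves and large genus, the isotopy classes of embedded free-boundary minimal surfaces in the ball correspond exactly to the trees with $b$ edges. Every tree also occurs outside the ball, with any sufficiently large number of ends.

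The surfaces are stackings of the equatorial disk, or of its exterior, and have no imposed symmetry. We write the tree as a Temperley--Lieb word and realize each letter by a cluster of catenoidal bridges at several scales. Single bridges at adjacent levels attract, but any two clusters repel. This allows the letters to be placed in any order.
\end{abstract}

\medskip\noindent{\small\textit{2020 Mathematics Subject Classification.} 53A10; 53C42.}

\section{Introduction}

We write $\Ball\subset\R^3$ for the closed unit ball, $\Sph$ for its boundary and $\Ext$ for the closure of its complement.

\paragraph{The objects.} A \emph{free-boundary minimal surface} in $\Ball$ or in $\Ext$ will always be smooth, connected and properly embedded. Its boundary is its intersection with $\Sph$, and there it is orthogonal to $\Sph$. Its \emph{boundary graph} has a vertex for each component of $\Sph\setminus\partial\Sigma$ and an edge for each boundary curve. By the Jordan curve theorem it is a tree.

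\paragraph{The realization problem.} Karpukhin, Kusner, McGrath and Stern~\cite{KKMS} proved that $\Ball$ contains free-boundary minimal surfaces of every genus $\gamma\geq0$ with any number $b\geq1$ of boundary curves. These two numbers do not determine the embedding. The missing invariant was identified by Chu and Franz~\cite{ChuFranz}: two free-boundary minimal surfaces in $\Ball$ with equal genus and isomorphic boundary graphs are smoothly isotopic. They asked which graphs occur, and how the answer depends on the genus. The known information is of three kinds.
\begin{itemize}[nosep]
\item The surfaces of~\cite{KKMS} realize all stars, in every genus.
\item In genus zero only stars occur, because the surfaces are radial graphs~\cite{KusnerMcGrath,ChuFranz}.
\item Some further trees come from highly symmetric constructions. For example, the surfaces of Kapouleas and Li~\cite{KapouleasLi} realize the path with three edges.
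\end{itemize}
Outside the ball, Kozyrev~\cite{Kozyrev} recently realized every topological type with at least two ends. He asked which trees occur there for a given type, and in particular whether three boundary curves can be nested.

\paragraph{Main results.} Let $T$ be a finite tree with $b\geq1$ edges.

\begin{introthm}\label{thm:ball}
There is $\gamma_0=\gamma_0(T)$ such that for every $\gamma\geq\gamma_0$ the ball $\Ball$ contains a free-boundary minimal surface of genus $\gamma$ with boundary graph $T$.
\end{introthm}

\begin{introcor}\label{cor:isotopy}
A finite graph is the boundary graph of a free-boundary minimal surface in $\Ball$ if and only if it is a tree with at least one edge. For each $b\geq1$ and all sufficiently large $\gamma$, the boundary graph gives a bijection from the isotopy classes of such surfaces with genus $\gamma$ and $b$ boundary curves to the isomorphism classes of trees with $b$ edges.
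\end{introcor}

\begin{proof}
There are finitely many trees with $b$ edges, so Theorem~\ref{thm:ball} gives surjectivity. Injectivity is the theorem of Chu and Franz quoted above.
\end{proof}

\begin{introthm}\label{thm:exterior}
Let $\ell\geq\max(2b,3)$. For all sufficiently large $\gamma$, the exterior $\Ext$ contains a free-boundary minimal surface of genus $\gamma$ with boundary graph $T$, finite total curvature and $\ell$ parallel catenoidal ends.
\end{introthm}

In particular, three nested boundary curves occur outside the ball.

\paragraph{The construction.} We stack sheets $0,\dots,L$ close to the equatorial plane. A bridge \emph{of level $j$} is a small catenoid, or a half catenoid standing on $\Sph$, that joins sheets $j-1$ and $j$. Reading the levels of the half bridges around the equator gives a word. This word determines the boundary graph, and every tree comes from some word. The difficulty is to balance the bridges in a prescribed order. Two bridges interact like logarithmic charges, with strength $\langle\eta_j,\eta_{j'}\rangle$, where $\eta_j=\mathbf e_j-\mathbf e_{j-1}\in\R^{L+1}$. Adjacent levels therefore attract, and a general word has no reason to admit an equilibrium.

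\paragraph{Why clusters help.} Consider instead a long half catenoid from sheet $0$ to sheet $k$. Its charge is $\beta_k=\mathbf e_k-\mathbf e_0$, and all products $\langle\beta_k,\beta_{k'}\rangle$ are positive. So long half catenoids repel each other and have an equilibrium in every cyclic order. Each of them crosses the intermediate sheets along small half circles, and we resolve each crossing by a ring of much smaller bridges. A ring can be turned so that it has either two half bridges or none. This choice has almost no effect on the forces, but it lets the resulting \emph{cluster} spell any letter of level at most $k$. In the ball we can then use a periodic equilibrium to carry a word that is not periodic. The numbers of bridges in the rings adjust the genus.

\paragraph{Related methods.} Half bridges on $\Sph$ were used by Folha, Pacard and Zolotareva~\cite{FPZ}. Symmetric stackings of the disk are due to Kapouleas and Wiygul~\cite{KapouleasWiygul} and to Carlotto, Schulz and Wiygul~\cite{CSW}. Matching necks to logarithmic solutions of the linearized equation follows Kapouleas~\cite{Kap17}. The force equations, and the balanced ring around one neck, come from Traizet~\cite{Traizet}; our rings are a small-angle form of the desingularization in~\cite{Kap97}. From~\cite{Kozyrev} we take the organization by height and force residuals, the sources at the waists, and the combination of Brouwer's theorem with a Killing identity. To our knowledge, the repelling clusters and their use to prescribe a word are new. Apart from standard elliptic theory and one classical identity, the proofs of Theorems~\ref{thm:ball} and~\ref{thm:exterior} are self-contained.

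\paragraph{Structure of the proof.}
\begin{enumerate}[nosep]
\item Trees are encoded by words (Section~\ref{sec:def}).
\item The matching equations (Section~\ref{sec:green}) are solved for clusters, in a way that survives small errors (Section~\ref{sec:finite}).
\item For any well-separated configuration, the minimal surface equation is reduced to the matching equations with small errors (Sections~\ref{sec:approx}--\ref{sec:nonlinear}).
\item Section~\ref{sec:proof} checks embeddedness and computes the graph and the genus.
\end{enumerate}

\paragraph{What is not claimed.} We do not estimate $\gamma_0(T)$; some threshold is needed, by the restriction in genus zero. Theorem~\ref{thm:exterior} says nothing about small genus or few ends.

\section{Definitions and conventions}\label{sec:def}

\subsection{Parameters}

We treat $\Ball$ and $\Ext$ together. In the \emph{interior case} $D=\{|z|\leq1\}\subset\C$, and in the \emph{exterior case} $D=\{|z|\geq1\}$. The vectors $\mathbf e_0,\dots,\mathbf e_L$ are the standard basis of $\R^{L+1}$, and $\eta_j,\beta_k$ are as in the introduction. For a fixed $\delta\in(0,\frac1{10})$ and $\tau\to0$ put
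\[
 s=|\log\tau|,\qquad R=\tau^\delta,\qquad \rho=\tau^{2/3},\qquad \rho'=\tau^{5/6}.
\]
In Section~\ref{sec:finite}, $\delta$ is arbitrary, and \emph{polynomial} means at most $Cs^C$ with $C$ independent of $\tau$.

From Section~\ref{sec:approx} on, $A\lesssim B$ means that $|A|\leq R^{-C}B$ for small $\tau$, where $C$ is an \emph{absolute} constant. Only the smallness of $\tau$ may depend on $L$ and $\delta$. The symbol is used finitely often. We may therefore fix $\delta$, once and for all, so that each bound $A\lesssim\tau^a$ below implies $|A|\leq\tau^{a-1/100}$.

\subsection{Words}

Draw horizontal strands numbered $0,\dots,L$. The \emph{letter} $\sh_j$, $1\leq j\leq L$, replaces short parallel arcs of strands $j-1$ and $j$ by two U-turns. A \emph{word} is a diagram obtained by placing letters side by side; these are the Temperley--Lieb diagrams of~\cite{Kauffman}, with closed loops retained. Wrapping a word around the equator gives a system of curves on $\Sph$. We call its adjacency tree the \emph{graph} of the word. Two moves preserve the graph.
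\begin{enumerate}[nosep,label=(W\arabic*)]
\item Replace $\sh_j\sh_{j\pm1}\sh_j$ by $\sh_j$. This is an isotopy.
\item If the letter of the lowest or the highest level occurs exactly once, delete it together with the outermost strand. This undoes a band sum with a circle that bounds an empty cap.
\end{enumerate}

\begin{lemma}\label{lem:word}
For every $n\geq2b$, the tree $T$ is the graph of a nonempty word on $n$ strands. For $n=2b$ or $n=2b+1$ the word can be taken of even length.
\end{lemma}

\begin{proof}
Root $T$ and realize it by $b$ disjoint round circles centred on one line. Each side of the line carries the same noncrossing matching $\Pi$ of $2b$ points. So $T$ is the graph of the diagram on $2b$ strands that has a copy of $\Pi$ attached to each of its two ends, and nothing else.

This diagram is isotopic to a word. Indeed, $\sh_1\sh_3\cdots\sh_{2b-1}$ has the matching $\{0,1\},\{2,3\},\dots$ at both ends. Any other matching contains an arc $\{j-1,j\}$ directly beneath an arc $\{i,i'\}$. Replacing these by $\{i,j-1\}$ and $\{j,i'\}$ lowers the total length of the arcs, and attaching $\sh_j$ undoes the replacement without creating a loop. Apply induction at each end. Finally, reversing (W2) adds one strand and one letter.
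\end{proof}

\section{Green functions and pole fields}\label{sec:green}

Normal variations of $D$ preserve orthogonality to $\Sph$ to first order if they satisfy the \emph{Robin condition} $\partial_{|z|}u=u$ on the unit circle.

Fix a smooth function $\kappa(|z|)$ that vanishes near $0$ and equals $|z|^{-2}-1$ for $|z|\geq\frac14$. In the interior case put $\psi=\Delta(\kappa z)$, which is supported in $\{|z|\leq\frac14\}$. In the exterior case put $\psi=0$. For $|z|,|p|\leq1$ and $w=z\bar p$ define, in the two cases respectively,
\begin{align*}
 G(z,p)&=\log|z-p|+\log|1-w|+1-2\Ree\bigl[(1-w)\log(1-w)\bigr]+\kappa(|z|)\Ree w,\\
 G(1/\bar z,1/\bar p)&=\log|z-p|+\log|1-w|+1+2\Ree\bigl[w^{-1}(1-w)\log(1-w)\bigr].
\end{align*}
Put $\cK(\theta)=\frac12G(e^{\ii\theta},1)$.

\begin{lemma}\label{lem:green}
\begin{enumerate}[nosep]
\item In the interior of $D$, $\Delta_zG=2\pi\delta_p+\Ree(\bar p\psi)$. The Robin condition holds away from $p$. The function $G$ is invariant under simultaneous rotations and reflections of $z$ and $p$.
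\item If $z=e^{\ii(x+\zeta)}$ and $p=e^{\ii(x+\zeta')}$ with $x\in\R$ and $|\zeta|,|\zeta'|\leq\epsilon\ll1$, then
\[
 G=\log|\zeta-\zeta'|+\log|\zeta-\bar\zeta'|+1+O(\epsilon|\log\epsilon|).
\]
The remainder has gradient $O(|\log|\zeta-\bar\zeta'||)$.
\item In the interior case $\cK=\frac12-\sum_{n\geq2}\frac{\cos n\theta}{n-1}$. As $\theta\to0$,
\[
 \cK=\log|\theta|+\tfrac12+o(1),\qquad \cK'=\theta^{-1}+O(1),\qquad \cK''=-\theta^{-2}+O(|\log|\theta||).
\]
\item In the exterior case $\cK=-\frac12-\sum_{n\geq1}\frac{\cos n\theta}{n+1}$, and $\cK''<0$ on $(0,2\pi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $|z|=1$ the sum of the two logarithms is $-2\Ree\sum_{n\geq1}w^n/n$, and its radial derivative is $1$. The remaining terms are
\[
 1+(2+\kappa)\Ree w-2\Ree\sum_{n\geq2}\frac{w^n}{n(n-1)}\qquad\text{and}\qquad -1+2\Ree\sum_{n\geq1}\frac{w^n}{n(n+1)} .
\]
Since $\kappa(1)=0$ and $\kappa'(1)=-2$, the boundary condition and the series for $\cK$ follow term by term. In the exterior case the inversion reverses the radial derivative. The rest of (1)--(3) is read off from the definition.

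For (4), the series gives $\cK''=-\frac14\csc^2\frac\theta2-\cK$. Integrating the Poisson kernel in the radius,
\[
 -\cK=\frac12\int_0^1\frac{(1-r^2)\,dr}{(1-r)^2+4r\sin^2\frac\theta2}\leq\frac12\csc^2\frac\theta2\int_0^1\frac{1-r}{1+r}\,dr<\frac14\csc^2\frac\theta2 .\qedhere
\]
\end{proof}

\begin{definition}\label{def:config}
A \emph{configuration} is a finite set of bridges $e$, each with a level $j(e)$, a centre $p_e\in D$ and a waist $a_e>0$, together with a homogeneous term $u^0$. Put $\eta_e=\eta_{j(e)}$. If $|p_e|=1$, then $e$ is a \emph{half bridge} and $\iota_e=\frac12$. Otherwise it is a \emph{full bridge} and $\iota_e=1$. The \emph{pole field} is
\[
 u=(u_0,\dots,u_L)=u^0+\sum_e\iota_ea_e\eta_e\,G(\cdot,p_e).
\]
In the interior case $u^0=\Ree(\bar\lambda z)$, where $\lambda\in\C^{L+1}$ has zero sum and is one of the unknowns. In the exterior case $u^0=\tau s(1+\log|z|)\,c$ for a fixed $c\in\R^{L+1}$.
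\end{definition}

Put $U_e=u-a_e\eta_e\log|z-p_e|$. The \emph{height}, \emph{force} and \emph{moment residuals} are
\[
 \cH_e=\langle\eta_e,U_e(p_e)\rangle-2a_e\log\frac2{a_e},\qquad
 \cF_e=\nabla\langle\eta_e,U_e\rangle(p_e),\qquad
 \cM=\sum_e\iota_ea_ep_e\,\eta_e .
\]
At a half bridge, $\cF_e$ means the symmetric derivative along the circle; the pole of $e$ does not contribute to it. The moment is used only in the interior case. We mark one half bridge $e_0$ and let $\cR$ be the vector of all residuals except $\cF_{e_0}$.

\begin{definition}\label{def:admissible}
A configuration is \emph{admissible} if the following hold.
\begin{itemize}[nosep]
\item There are at most $1/R$ bridges, and every level has at least one.
\item $\frac34\leq|p_e|\leq\frac43$ and $R\tau\leq a_e\leq\tau/R$. The coefficients of $u^0$ are at most $\tau/R$.
\item The centres are at least $10R$ apart, and the full centres are at least $10R$ from the circle.
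\end{itemize}
It is \emph{ordered} if, for each $j$, $u_j-u_{j-1}\geq R\tau$ at all points at distance at least $\rho$ from the centres of level $j$.
\end{definition}

\section{The finite matching problem}\label{sec:finite}

\subsection{Skeletons}

A \emph{skeleton} consists of points $e^{\ii x_\nu}$, $1\leq\nu\leq M$, in cyclic order, with \emph{types} $k(\nu)\in\{1,\dots,L\}$ and waists $a_\nu$. Its charges are $g_\nu=a_\nu\beta_{k(\nu)}$, and its field is $u^0+\frac12\sum g_\nu G(\cdot,e^{\ii x_\nu})$. The regular value and regular derivative of the field at the point $\nu$ are
\begin{equation}\label{eq:V}
\begin{aligned}
 V_\nu&=u^0(e^{\ii x_\nu})+\tfrac12g_\nu+\sum_{\nu'\neq\nu}g_{\nu'}\cK(x_\nu-x_{\nu'}),\\
 V'_\nu&=\partial_\theta u^0(e^{\ii x_\nu})+\sum_{\nu'\neq\nu}g_{\nu'}\cK'(x_\nu-x_{\nu'}).
\end{aligned}
\end{equation}
We fix $x_1$ and consider the equations
\begin{equation}\label{eq:skeleton}
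 \langle\beta_{k(\nu)},V_\nu\rangle=2a_\nu\log\frac2{a_\nu},\qquad
 \langle\beta_{k(\nu)},V'_\nu\rangle=0\quad(\nu\neq1),\qquad
 \sum_\nu g_\nu e^{\ii x_\nu}=0 .
\end{equation}
The last one is imposed only in the interior case.

Put $a_\nu=\tau\alpha_\nu$ and $\Gamma_{\nu\nu'}=\langle\beta_{k(\nu)},\beta_{k(\nu')}\rangle\in\{1,2\}$, and let
\[
 W(\alpha,x)=\frac12\sum_{\nu\neq\nu'}\Gamma_{\nu\nu'}\alpha_\nu\alpha_{\nu'}\cK(x_\nu-x_{\nu'})-\sum_\nu\alpha_\nu^2\Bigl(s+\log\frac2{\alpha_\nu}\Bigr).
\]
In the interior case, \eqref{eq:skeleton} are the equations for a critical point of $W$ under the moment constraint, with multiplier $\lambda/\tau$. In the exterior case they are the equations for a critical point of $W$ plus a linear function of $\alpha$.

\begin{definition}
A family of solutions of~\eqref{eq:skeleton}, with $\tau\to0$, is \emph{good} if it has the following properties.
\begin{enumerate}[nosep,label=(S\arabic*)]
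\item Type $L$ occurs, the points are at least $1/(Cs)$ apart, $C^{-1}\leq\alpha_\nu\leq C$, and in the interior case $\lambda=0$.
\item $V_\nu=\tau s(c+o(1))$ uniformly in $\nu$, where $c_0<\dots<c_L$ and $2(c_L-c_1)<\delta(c_1-c_0)$. At distance at least $s^{-2}$ from the points, consecutive components of the field increase by at least $2\tau$.
\item The derivative of~\eqref{eq:skeleton}, divided by $\tau$, in the variables $(\alpha,x,\lambda/\tau)$ has an inverse of polynomial norm.
\end{enumerate}
\end{definition}

\begin{proposition}[Exterior skeletons]\label{prop:ext}
Let $L\geq2$, $M\geq1$, $c_0=-1$ and $c_k=1-(L-k)\epsilon$ for $k\geq1$, with $\epsilon>0$ small and fixed. For all small $\tau$ there are good exterior skeletons with $M$ points of type $L$.
\end{proposition}

\begin{proof}
Take a regular polygon with equal waists. The forces vanish by symmetry. The height equation has the form $2s+C\alpha=2\alpha(s+\log(2/\alpha))$, so it has a solution $\alpha=1+O(1/s)$. At distance at least $s^{-2}$ from the points, the field is $u^0+O(\tau\log s)$. This gives (S1) and (S2). In the Hessian of $W$ the $\alpha$-block is $-2s\,\mathrm{Id}+O(1)$ and the mixed block is $O(1)$. With $x_1$ fixed, the $x$-block is uniformly negative definite by Lemma~\ref{lem:green}(4). This gives (S3).
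\end{proof}

In the ball the heights of the sheets must be produced by the charges, so the number of points has to grow.

\begin{proposition}[Interior skeletons]\label{prop:int}
Let $L\geq3$, let $p$ be a large integer, and put $p_k=p+2k$ and $P=\sum_kp_k$. Let $k_1,\dots,k_P$ be any sequence in which each type $k$ appears $p_k$ times. For all large $m$ there are $\tau=\tau(m)$ and an interior skeleton whose types repeat this sequence $m$ times. These skeletons form a good family, and $s/m$ tends to a positive limit.
\end{proposition}

\begin{proof}
\emph{Existence.} We take $\lambda=0$ and points $(\xi_i+2\pi j)/m$, where $1\leq i\leq P$ and $0\leq j<m$. The waist $\tau\alpha_i$ depends only on the \emph{class} $i$. The moment then vanishes. Normalize $\xi_1=0$ and $\sum\alpha_i=1$, and treat $\sigma=(s-\log m)/m$ as an unknown. By Lemma~\ref{lem:green}(3),
\begin{equation}\label{eq:orbit}
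 \sum_j\cK\Bigl(\frac{\xi+2\pi j}m\Bigr)=\frac m2+\log\Bigl|2\sin\frac\xi2\Bigr|-\sum_{l\geq1}\frac{\cos l\xi}{l(lm-1)} .
\end{equation}
The last sum is $O(1/m)$ uniformly, and also in $C^2$ on compact subsets of $(0,2\pi)$. Let $\Gamma$ now denote the $P\times P$ matrix $\langle\beta_{k_i},\beta_{k_{i'}}\rangle$. Up to errors $O(1/m)$ in $C^1$, the equations become
\[
 \Gamma\alpha=4\sigma\alpha,\qquad \sum_{i'\neq i}\Gamma_{ii'}\alpha_{i'}\cot\frac{\xi_i-\xi_{i'}}2=0 .
\]
The first is solved by the Perron eigenvector of $\Gamma$, whose eigenvalue $\Lambda=4\sigma$ is simple. The second is solved by the maximum point of $\sum_{i\neq i'}\Gamma_{ii'}\alpha_i\alpha_{i'}\log|\sin\frac12(\xi_i-\xi_{i'})|$ on $\{0=\xi_1<\dots<\xi_P<2\pi\}$. This function has negative definite Hessian and tends to $-\infty$ at the boundary.

By rotation invariance the force equation for $i=1$ follows from the others, also for finite $m$. The remaining system has a block triangular, invertible derivative in the limit. So it has a nearby solution for large $m$. This solution satisfies (S1), and $2s=\frac12\Lambda m+O(\log m)$.

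\emph{Heights.} Summing $G$ over each class shows that the field is
\[
 \tau\sum_i\alpha_i\beta_{k_i}\Bigl(\frac m2+\log|z^m-e^{\ii\xi_i}|+O(1)\Bigr).
\]
The Perron eigenvector is $\alpha_i=1/(\Lambda-p_{k_i})$, with $\sum_kp_k/(\Lambda-p_k)=1$. Hence $V_\nu=\tau s(c+o(1))$, and the same holds for the field at distance at least $s^{-2}$ from the points. Here
\[
 c_k=\frac2\Lambda\,\frac{p_k}{\Lambda-p_k}\quad(k\geq1),\qquad c_0=-\sum_{k\geq1}c_k .
\]
These numbers increase strictly. Since $\Lambda\geq2p_L$, we have $c_L/c_1\to1$ as $p\to\infty$. So (S2) holds for large $p$. Property (S3) is the next lemma.
\end{proof}

\begin{lemma}\label{lem:bloch}
These skeletons satisfy \textup{(S3)}.
\end{lemma}

\begin{proof}
The Hessian of $W$ commutes with the rotation by $2\pi/m$. It therefore splits over the variations
\[
 \dot\alpha_\nu=A_ie^{\ii nx_\nu},\qquad \dot x_\nu=Y_ie^{\ii nx_\nu}\qquad(\nu\text{ in class }i),
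\]
with $A,Y\in\C^P$ and $n$ modulo $m$. By conjugation we may assume $0\leq n\leq m/2$. Let $Y^\perp$ be the part of $Y$ orthogonal to $\mathbf1=(1,\dots,1)$, and put $Z=\sum_i(A_i-\ii n\alpha_iY_i)\beta_{k_i}$. The linearized constraint is void for $n\neq1$, and it reads $Z=0$ for $n=1$. Below, $C$ and $c'$ are positive constants independent of $m$ and $n$.

For $\nu$ in class $i$ and $q=0,1,2$, let $S_q^n=S_q^n(i,i')$ be the sum of $\cK^{(q)}(\theta)e^{-\ii n\theta}$ over $\theta=x_\nu-x_{\nu'}$, where $\nu'\neq\nu$ runs through class $i'$. The force equations say that $\sum_{i'}\Gamma_{ii'}\alpha_{i'}S^0_1=0$. Using them, the Hessian divided by $m$ is
\begin{align*}
 Q_n={}&\sum_{i,i'}\Gamma_{ii'}\Bigl[\bar A_iA_{i'}S_0^n-2\alpha_{i'}\Ree(\bar A_iY_{i'}S_1^n)+\alpha_i\alpha_{i'}\bigl(|Y_i|^2S_2^0-\bar Y_iY_{i'}S_2^n\bigr)\Bigr]\\
 &-\sum_i\Bigl(2s+2\log\frac2{\alpha_i}-3\Bigr)|A_i|^2 .
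\end{align*}

\emph{The mode $n=0$.} The form $Q_0$ depends on $Y$ only through $Y^\perp$. By~\eqref{eq:orbit}, $S_0^0=\frac m2+O(\log m)$ and $S_1^0=O(m)$. For $i\neq i'$ also $S_2^0=-\frac14m^2\csc^2\frac12(\xi_i-\xi_{i'})+O(m)$. Hence
\begin{equation}\label{eq:Qsharp}
 Q^\sharp:=Q_0-\tfrac m2\langle A,\Gamma A\rangle\leq-c'\bigl(m|A|^2+m^2|Y^\perp|^2\bigr).
\end{equation}
Since $\Lambda$ is simple and $2s=\frac12\Lambda m+O(\log m)$, the form $Q_0$ obeys a bound of the same kind when $A\perp\alpha$. Differentiating the critical point equations in the direction $(\alpha,0)$ shows that this vector is an eigenvector of $Q_0$ with eigenvalue $2$. So $Q_0$ is uniformly nondegenerate modulo the rotation $(0,\mathbf1)$.

\emph{Comparison with $n=0$.} The Fourier coefficients of $\cK$ are $\hat\cK(0)=\frac12$, $\hat\cK(\pm1)=0$ and $\hat\cK(n)=-1/(2|n|-2)$ otherwise. Put $\hat k_q(n)=(\ii n)^q\hat\cK(n)$. For $i\neq i'$ and $\xi=\xi_i-\xi_{i'}$ we have, in the sense of Abel summation,
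\[
 S_q^n=m\sum_l\hat k_q(n+lm)e^{\ii l\xi}.
\]
For $l\neq0$, the difference $\hat k_q(n+lm)-\hat k_q(lm)$ is $O(n/(lm)^2)$ if $q\leq1$, and $\frac n2\sgn l+O(n/(lm)^2)$ if $q=2$. So for $n\geq1$ the quantities $D_q=S_q^n-S_q^0-m(\hat k_q(n)-\hat k_q(0))$ satisfy
\[
 D_0,D_1=O(1),\qquad D_2=\tfrac\ii2\,mn\cot\tfrac\xi2+O(1)\qquad(i\neq i').
\]
For $i=i'$, subtract the term $\cK^{(q)}(\theta)(e^{-\ii n\theta}-1)$ with $\theta=\xi/m$ and let $\xi\to0$. By Lemma~\ref{lem:green}(3) the poles cancel, and $D_q=O(n^q)$.

The cotangent matrix is antisymmetric, so its Hermitian form vanishes at $\mathbf1$. We obtain
\[
 Q_n=Q^\sharp+m\hat\cK(n)|Z|^2+O\bigl(|A|^2+n^2|Y|^2+mn|Y||Y^\perp|\bigr).
\]

\emph{Low modes.} Since $\sum\alpha_i\beta_{k_i}$ stays away from zero, $n|Y|\leq C(|Z|+|A|+n|Y^\perp|)$. For every $\epsilon>0$ the error term is therefore at most
\[
 (\epsilon m^2+C_\epsilon n^2)|Y^\perp|^2+C_\epsilon(|A|^2+|Z|^2).
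\]
Choose $\epsilon$ small, and then $\omega>0$ small. For $2\leq n\leq\omega m$ we have $m\hat\cK(n)\leq-1/(2\omega)$, so~\eqref{eq:Qsharp} absorbs the rest of the error. This gives
\begin{equation}\label{eq:Qneg}
 Q_n\leq-c'(|A|^2+|Y|^2).
\end{equation}
For $n=1$ the same bound holds on $\{Z=0\}$. The map $(A,Y)\mapsto Z$ is onto the vectors with zero sum, because the $\beta_k$ span them. So the Lagrange system for $n=1$ has a polynomial inverse.

\emph{High modes.} Let $\omega m\leq n\leq m/2$. The $Y$-block is the sum of the terms $\frac12\Gamma_{ii'}\alpha_i\alpha_{i'}\cK''(\theta)|Y_i-Y_{i'}e^{-\ii n\theta}|^2$. Replacing $\cK''$ by $-\frac14\csc^2\frac\theta2$ costs $O(m|Y|^2)$ and makes all terms nonpositive. The terms with $i=i'$ and $\theta=2\pi/m$ alone give at most $-c'\omega^2m^2|Y|^2$. The bounds on $D_q$ give $S_0^n=O(\log m)$ and $S_1^n=O(m)$. Since $s\geq c'm$, \eqref{eq:Qneg} holds again for large $m$.

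Fixing $x_1$ removes the rotation at polynomial cost.
\end{proof}

\subsection{Clusters}

Take a good family. We replace each point $\nu$, of type $k$, by a \emph{cluster}. Use the coordinate $\zeta$ with $z=e^{\ii(x_\nu+\zeta)}$, in which the unit circle is the real axis. The cluster consists of the following.
\begin{itemize}[nosep]
\item A \emph{central} half bridge of level $1$ at $\zeta=0$, with waist $\sA_1=a_\nu$.
\item For each $j=2,\dots,k$, a \emph{ring} of $K=K_j$ points $\zeta_i=e^{y_i+\ii\varphi_i}$ with waists $a_i$, invariant under conjugation. Those of its points that lie in $D$ are centres of bridges of level $j$.
\end{itemize}
Here $K$ is even and $\varphi_i$ is close to $\pi(2i+\epsilon)/K$, with $\epsilon\in\{0,1\}$. If $\epsilon=0$, the ring contains two half bridges and we call it \emph{real}. If $\epsilon=1$, it contains none. Both $K$ and $\epsilon$ may vary from ring to ring. The marked bridge $e_0$ is the central bridge of cluster $1$.

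For the ring of level $j$ put $\sA_j=\sum a_i$ and $\sB_j=\sum a_iy_i$, and put $\sB_{k+1}=0$. The charge of the cluster is $g_\nu=\sum_j\sA_j\eta_j$. Define $V_\nu$ and $V'_\nu$ by~\eqref{eq:V} with these charges.

The rings will lie at very different scales. This leads to the \emph{decoupled system}, which has two parts. The \emph{ring equations} at level $j$ say that the derivatives $\partial_{a_i}$, $a_i^{-1}\partial_{y_i}$ and $a_i^{-1}\partial_{\varphi_i}$ of
\[
 E=\sum_{i\neq i'}a_ia_{i'}\log|\zeta_i-\zeta_{i'}|-\sA_{j-1}\sum_ia_iy_i+\bigl(\langle\eta_j,V_\nu\rangle-\sB_{j+1}\bigr)\sum_ia_i-\sum_ia_i^2\Bigl(\log\frac2{a_i}+\frac12\Bigr)
\]
vanish. In taking these derivatives, $\sA_{j-1}$, $\sB_{j+1}$ and $V_\nu$ are held fixed. The \emph{central equations} are
\begin{equation}\label{eq:central}
 \langle\eta_1,V_\nu\rangle-\sB_2=2a_\nu\log\frac2{a_\nu},\qquad
 a_\nu^{-1}\langle g_\nu,V'_\nu\rangle=0\quad(\nu\neq1),\qquad \sum_\nu g_\nu e^{\ii x_\nu}=0 .
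\end{equation}
All equations are divided by $\tau$. The variables are the logarithms of the waists, the $y_i$, $\varphi_i$ and $x_\nu$, and $\lambda/\tau$.

\begin{lemma}[One ring]\label{lem:ring}
Suppose that $a_i=a$, $y_i=\bar y$, the angles are equally spaced, $\sA_{j-1}=(K-1)a$, and $\log(2e^{\bar y}/(Ka))\geq3$. Then on variations of mean zero, the Hessian of $E/a^2$ in the variables $(a_i/a,y_i,\varphi_i)$ has an inverse bounded by an absolute constant.
\end{lemma}

\begin{proof}
Denote the variations by $(\alpha_i,Y_i,\Phi_i)$. Let $\theta$ be the unperturbed value of $\varphi_i-\varphi_{i'}$. To second order, $\log|\zeta_i-\zeta_{i'}|$ equals
\[
 \bar y+\log\Bigl|2\sin\frac\theta2\Bigr|+\frac{Y_i+Y_{i'}}2+\frac{\Phi_i-\Phi_{i'}}2\cot\frac\theta2+\frac{(Y_i-Y_{i'})^2-(\Phi_i-\Phi_{i'})^2}{8\sin^2(\theta/2)} .
\]
Take the Fourier mode $n$, $0<n<K$, with coefficients $(\alpha,Y,\Phi)$, and put $d=n(K-n)$. Summing over $\theta=2\pi l/K$, $0<l<K$, we have
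\[
 \sum\frac{\sin^2(n\theta/2)}{\sin^2(\theta/2)}=d,\qquad \sum\cot\frac\theta2\,\sin n\theta=K-2n .
\]
Hence the quadratic Taylor term of $E/a^2$ is
\[
 \frac d2|Y|^2-\Ree(\bar\alpha Y)+\Bigl[\Bigl(\sigma_n+1-\log\frac{2e^{\bar y}}a\Bigr)|\alpha|^2+(K-2n)\Ree(\ii\bar\alpha\Phi)-\frac d2|\Phi|^2\Bigr],
\]
where $\sigma_n=\sum\cos n\theta\,\log(2\sin\frac\theta2)$. Let $\psi_0$ be the digamma function and $\gamma_{\rm E}$ Euler's constant. Gauss's digamma theorem and the inequality $\psi_0(x)\leq1-\gamma_{\rm E}-1/x$ on $(0,1)$ give
\[
 \sigma_n=\log K+\gamma_{\rm E}+\tfrac12\bigl(\psi_0(\tfrac nK)+\psi_0(1-\tfrac nK)\bigr)\leq\log K+1-\frac{K^2}{2d}.
\]
So the coefficient of $|\alpha|^2$ is at most $-1-K^2/(2d)$. Completing the square and using $(K-2n)^2=K^2-4d$, the bracket is at most
\[
 -|\alpha|^2-2d^2K^{-2}|\Phi|^2\leq-|\alpha|^2-\tfrac12|\Phi|^2 .
\]
Now pair $(\alpha,Y,\Phi)$ with $(-\alpha,Y,-\Phi)$ in the Hessian. The coupling between $\alpha$ and $Y$ cancels in the real part, and what remains is uniformly positive.
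\end{proof}

\begin{proposition}\label{prop:decoupled}
There is $N$ such that the following holds for small $\tau$, for all choices of $\epsilon$ and of even $K\in[s^N,2s^N]$. The decoupled system has a solution in which every ring is a regular polygon with equal waists. The derivative of the system there has a polynomial inverse. In a cluster of type $k$, the ring of level $j$ has radius $\tau^{\theta_j+o(1)}$, where
\[
 \theta_j=\frac{2(c_k-c_{j-1})}{c_k-c_0},\qquad \delta>\theta_2>\dots>\theta_k>0 .
\]
At distance at least $s^{-2}$ from the points of the original skeleton, the pole field differs from the field of that skeleton by $o(\tau)$.
\end{proposition}

\begin{proof}
Fix $(a_\nu,x_\nu,\lambda)$ near the skeleton. For regular rings with radii $e^{\bar y_j}$, the ring equations reduce to
\begin{equation}\label{eq:regular}
 \sA_j=\frac{K_j}{K_j-1}\sA_{j-1},\qquad
 \sA_{j-1}\bar y_j-\sA_{j+1}\bar y_{j+1}+\langle\eta_j,V_\nu\rangle=\frac{2\sA_j}{K_j}\log\frac2{\sA_j},
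\end{equation}
where $\sA_{k+1}=0$. The first equations determine the $\sA_j$, from the inside outwards. They give $g_\nu=a_\nu(\beta_k+O(s^{-N}))$. The second equations then determine the $\bar y_j$, from the outside inwards.

Multiply the second equation by $\sA_j$, sum over $j$, and add $\sA_1$ times the first equation of~\eqref{eq:central}. The terms containing radii telescope. So that central equation becomes
\[
 a_\nu^{-1}\langle g_\nu,V_\nu\rangle=2a_\nu\log\frac2{a_\nu}+\sum_{j=2}^k\frac{2\sA_j^2}{a_\nu K_j}\log\frac2{\sA_j}.
\]
On a ball of radius $s^{-2}$, the reduced central equations thus differ from~\eqref{eq:skeleton} by $O(s^{C-N})$ in $C^2$. Here $C$ does not depend on $N$. For large $N$, (S3) and Newton's method give a solution within $O(s^{C-N})$ of the skeleton, after enlarging $C$. The reduced derivative still has a polynomial inverse.

Summing~\eqref{eq:regular} from $j$ to $k$ gives $a_\nu\bar y_j=-\tau s(c_k-c_{j-1}+o(1))$. The height equation gives $2a_\nu=\tau(c_k-c_0+o(1))$. Together with (S2) this gives the radii. The statement about the field follows for large $N$.

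It remains to invert the derivative of the ring equations in the ring variables, since the reduced derivative is its Schur complement. The variations of $\sA_j$ and $\sB_j$ see only the constant modes of a ring, and they affect only the mean equations. So the nonconstant modes of each ring decouple, and Lemma~\ref{lem:ring} inverts them. This inverse respects the conjugation symmetry, which also removes the constant angular mode. The other constant modes obey the linearization of~\eqref{eq:regular}, which is triangular. All bounds are polynomial.
\end{proof}

\subsection{Solving with errors}

\begin{theorem}\label{thm:finite}
In the situation of Proposition~\ref{prop:decoupled} there is a compact family $\cP$ of admissible cluster configurations with the following property. For every continuous map $\cE$ on $\cP$ whose components are at most $\tau^{6/5}$, the equation $\cR=\cE$ has a solution in $\cP$, and this solution is ordered.
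\end{theorem}

\begin{proof}
Choose $\varkappa>0$ smaller than $\frac15$ and than all the numbers $\theta_k$ and $\theta_j-\theta_{j+1}$, for all types. Let $\cP$ be the closed ball of radius $\tau^{\varkappa/2}$ around the solution $X_0$ of Proposition~\ref{prop:decoupled}. Its configurations are admissible, because $\theta_2<\delta$ and all $K$ are polynomial.

\emph{Comparison with the decoupled system.} Replace $\cR$ by the following quantities, divided by $\tau$:
\begin{itemize}[nosep]
\item all $\cH_e$, and $2\cM$;
\item at each ring bridge, the derivatives of $\langle\eta_e,U_e\rangle$ in the polar coordinates $y$ and $\varphi$ (only $y$ at a half bridge);
\item for $\nu\neq1$, the \emph{torque} $2a_\nu^{-1}\sum\iota_ea_e\,\partial_\theta\langle\eta_e,U_e\rangle(p_e)$, summed over the cluster, where $\theta=\arg z$.
\end{itemize}
This is an invertible linear change, of norm at most $\tau^{-1}$ times a polynomial. We claim that on $\cP$ these quantities differ from the decoupled equations by $O(\tau^\varkappa)$.

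Each cluster has diameter at most $\tau^{\theta_k+o(1)}$, and the derivatives of $G$ between different clusters are polynomial. So in the moment, in $u^0$ and in the interactions between clusters, all bridges may be moved to the centres of their clusters.

Within one cluster use Lemma~\ref{lem:green}(2). Its field is the sum of the terms $a_i\eta_j\log|\zeta-\zeta_i|$ over all ring points and the centre, plus $\frac12g_\nu$, plus a remainder. The values of the remainder are negligible. Its gradient is $\tau$ times a polynomial, and in the ring forces it is multiplied by $|\zeta_i|$. At level $j$, the potential of level $j-1$ is $\sA_{j-1}\log|\zeta|$ and that of level $j+1$ is $\sB_{j+1}$, up to errors controlled by the ratio of the radii. Other levels do not contribute. This proves the claim for the heights and the ring forces.

In the torque, the interactions within a cluster cancel in pairs, because $G$ is rotation invariant and symmetric. The only exception is the term containing $\kappa$, which is bounded by the diameter of the cluster. The self-interactions vanish by reflection. What remains is the second equation of~\eqref{eq:central}, and the claim follows.

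\emph{Solution.} The decoupled system has polynomial second derivatives on $\cP$. Let $\mathcal D$ be its derivative at $X_0$. Then $\cR=\cE$ takes the form $\mathcal D(X-X_0)=\mathsf e(X)$, where $\mathsf e$ is continuous and at most $\tau^\varkappa$ times a polynomial. The map $X\mapsto X_0+\mathcal D^{-1}\mathsf e(X)$ sends $\cP$ into itself, and Brouwer's theorem gives a solution.

\emph{Order.} Put $v=u_j-u_{j-1}$. Outside the half disks of radius $s^{-2}$ around the points of the original skeleton, $v\geq\tau$ by (S2). On such a half disk put $J=\Ree(ze^{-\ii x_\nu})$, which is close to $1$. Both $v$ and $J$ are harmonic and satisfy the Robin condition. Hence $\operatorname{div}(J^2\nabla(v/J))=0$, with the Neumann condition on the unit circle.

At the centres of levels $j\pm1$ we have $v\to+\infty$. At distance $\rho$ from a centre $p_e$ of level $j$,
\[
 v=2a_e\log(2\rho/a_e)+\cH_e+o(a_e)\geq a_e\geq2R\tau ,
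\]
because $|\cH_e|\leq\tau^{6/5}$ and $\tau/a_e$ is polynomial. The minimum principle for $v/J$ gives $v\geq R\tau$ wherever it is required.
\end{proof}

\section{The approximate surfaces}\label{sec:approx}

In Sections~\ref{sec:approx}--\ref{sec:nonlinear} the configuration is any admissible one, and all estimates are uniform in it. Fix a smooth cutoff $\chi$ that equals $1$ on $[0,1]$ and $0$ on $[\frac32,\infty)$.

\subsection{Coordinates}

Let $\chi_0(|z|)$ be a cutoff that equals $1$ on $[\frac12,2]$ and is supported in $(\frac14,4)$. We use $(z,t)$ as coordinates for the point
\[
 \chi_0\,(z\cos t,\ |z|\sin t)+(1-\chi_0)\,(z,t)\in\C\times\R .
\]
They are valid for small $|t|$, and for all $t$ where $|z|\geq4$. The condition $z\in D$ describes $\Ball$ or $\Ext$.

Put $\mu=\chi_0|z|+1-\chi_0$. The mean curvature of the graph $t=f(z)$, with respect to the upward normal, has linearization $\Delta(\mu f)$ at $f=0$. Near the circle write $z=e^{\varrho+\ii\theta}$. There the Euclidean metric is
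\[
 e^{2\varrho}\bigl(d\varrho^2+\cos^2t\,d\theta^2+dt^2\bigr),
\]
and $\Sph=\{\varrho=0\}$. A graph is orthogonal to $\Sph$ exactly when $f_\varrho=0$ there. This is the Robin condition for $\mu f$.

\subsection{The pregluing}

Near a bridge $e$ of level $j$ put $\xi=\log(z/p_e)$, $r=|\xi|$ and $\hat a=a_e/|p_e|$. Let $t_e$ be the mean of the components $j-1$ and $j$ of $U_e(p_e)/|p_e|$. Let $\Theta_e^\uparrow$ be the function
\[
 \pm\,\chi(r/R)\,\frac{\cos(\theta-\arg p_e)}{2|p_e|},
\]
with the upper sign on sheet $j$ and the lower sign on sheet $j-1$. It is zero on the other sheets. On sheet $k$ define
\[
 f_k=u_k/\mu-\sum_e\cH_e\Theta_e^\uparrow .
\]
The correction removes the height residuals exactly. Indeed, on the two sheets joined by $e$, Lemma~\ref{lem:green} gives
\[
 f_k-t_e\mp\hat a\log(2r/\hat a)\lesssim\tau r\qquad(\rho\leq r\leq R).
\]
Since $\arcosh x=\log2x+O(x^{-2})$, it follows that
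\begin{equation}\label{eq:match}
 f_k-\bigl(t_e\pm\hat a\arcosh(r/\hat a)\bigr)\lesssim\tau\rho+\tau^3/\rho^2\lesssim\tau^{5/3}\qquad(\rho\leq r\leq4\rho).
\end{equation}
The same bounds hold for all derivatives up to order four, scaled by powers of $r$.

\begin{definition}
The \emph{pregluing} $\mathsf M$ consists of the following pieces.
\begin{itemize}[nosep]
\item For $r\leq\rho$, the catenoid $(\xi,t)=(\hat a\cosh\sigma\,e^{\ii\phi},\ t_e+\hat a\sigma)$, or its half over $D$.
\item For $r\geq2\rho$, the graphs of the $f_k$.
\item In between, the interpolation of the two graphs by $\chi(r/\rho)$.
\end{itemize}
Here $r$ refers only to the bridges attached to the sheet in question.
\end{definition}

Define a transverse field $\n$ along $\mathsf M$ as follows. For $r\leq\rho/2$ it is the unit normal of the catenoid in the flat metric $|d\xi|^2+dt^2$. For $r\geq\rho$ it is $(-1)^k\partial_t$ on sheet $k$. In between we interpolate by $\chi(2r/\rho)$.

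For a function $h$ on $\mathsf M$ let $\mathsf M_h$ be the surface displaced by $h\n$ in these coordinates. On sheet $k$ we write $h^\uparrow=(-1)^kh$ for the upward displacement; this also defines $\Theta_e$. On a half catenoid, both $\mathsf M$ and $\n$ extend symmetrically under $\varrho\mapsto-\varrho$. So if $h$ is small at the local scale and satisfies the Neumann condition, then $\mathsf M_h$ stays on the correct side of $\Sph$ and meets it orthogonally along its boundary.

Choose a smooth scale function $\fr$, depending continuously on the configuration. It equals $r$ for $r\leq R$ and is comparable to $R\max(1,|z|)$ elsewhere. A \emph{patch} is a piece of $\mathsf M$ of size $\fr$, rescaled to unit size; on the catenoids it is a unit square in $(\sigma,\phi)$. We fix a H\"older exponent $\alpha\in(0,1)$ and use two spaces.
\begin{itemize}[nosep]
\item $\cX$ consists of the Neumann functions, normed by the supremum of the $C^{2,\alpha}$ norms on patches.
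\item $\cY$ is normed by the supremum of the $C^{0,\alpha}$ norms on patches, multiplied by $\max(1,|z|)$.
\end{itemize}
Put $\bH(h)=\mu\fr^2H(\mathsf M_h)$, where the Euclidean mean curvature $H$ is taken on the side of $\n$. Let $\cL$ be the derivative of $\bH$ at $0$. Its two models are
\[
 \cL_{\rm cat}=\partial_\sigma^2+\partial_\phi^2+2\sech^2\sigma,\qquad \cL_0h=\mu\fr^2\Delta(\mu h).
\]

\paragraph{Sources.} Fix a smooth bump function $\chi_1\geq0$ supported in $(-1,1)$. The \emph{sources} are the linear combinations of the following functions.
\begin{enumerate}[nosep,label=(\alph*)]
\item $\chi_1(\sigma)\cos\phi$ and $\chi_1(\sigma)\sin\phi$ on a full bridge, and $\chi_1(\sigma)\sin\phi$ on a half bridge.
\item $\cL_0\Theta_e$. This is supported in $\{R\leq r\leq2R\}$, because $\cL_0\cos(\theta-\arg p_e)=0$.
\item In the interior case, $(-1)^k\mu\fr^2\Ree(\bar b_k\psi)$ on sheet $k$, with coefficient $b_k\in\C$.
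\end{enumerate}

\begin{lemma}\label{lem:estimates}
\begin{enumerate}[nosep]
\item If $\|h\|_\cX,\|h'\|_\cX\leq\tau^{5/4}$, then
\[
 \|\bH(h)-\bH(h')-\cL(h-h')\|_\cY\lesssim\tau^{-1}(\|h\|_\cX+\|h'\|_\cX)\|h-h'\|_\cX .
\]
\item As maps from $\cX$ to $\cY$, $\cL-\cL_{\rm cat}\lesssim\tau^{1/3}$ on $\{r\leq4\rho\}$, and $\cL-\cL_0\lesssim\tau^{1/6}$ outside $\{r<\rho'\}$.
\item $\bH(0)=q_0+q_*$, where $\|q_0\|_\cY\lesssim\tau^{4/3}$ and $q_*$ is the source with coefficients $0$, $-\cH_e$ and $\cM_k$ in \textup{(a)}, \textup{(b)} and \textup{(c)}.
\end{enumerate}
\end{lemma}

\begin{proof}
On a patch, dilate the ambient coordinates by $1/\fr$. Then $\bH(h)/\fr$ is a smooth function of the $2$-jet of the dilated surface and the $1$-jet of the dilated metric. These range in a fixed compact set, modulo translations. The displacement is $h\n/\fr$, so the second derivative of $\bH$ in $h$ is $O(1/\fr)$. Since $\fr\geq R\tau/2$, this gives (1). On the ends, $1/\fr$ also supplies the weight of $\cY$.

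On $\{r\leq4\rho\}$, the dilated metric differs from a constant multiple of the flat one by $\lesssim\fr$, because $|t|\lesssim\tau$. The surface differs from the catenoid by~\eqref{eq:match}, and $\n$ differs from its normal by $\lesssim\tau/\rho$. This gives the first part of (2). It also gives $\bH(0)\lesssim\rho^2+\tau^{5/3}\lesssim\tau^{4/3}$ on this region.

Outside $\{r<\rho'\}$ the surface is a graph with heights $\lesssim\tau$ on patches; on the ends we first subtract a constant. After dilation, the surface and $\n$ are within $\lesssim\tau/\fr$ of a plane and its vertical field. This gives the second part of (2). Outside $\{r<2\rho\}$ it also gives
\[
 \bH(0)-(-1)^k\cL_0f_k\lesssim\tau^2/\fr\lesssim\tau^{4/3}/\max(1,|z|).
\]
By Lemma~\ref{lem:green}(1), $(-1)^k\cL_0f_k=q_*$ there.
\end{proof}

\section{The linear problem}\label{sec:linear}

\begin{proposition}\label{prop:linear}
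There are linear maps $\mathsf P\colon\cY\to\cX$, $\mathsf E\colon\cY\to\cY$ and $\mathsf S$ from $\cY$ to the sources such that
\[
 \cL\mathsf Pq=q+\mathsf Sq+\mathsf Eq,\qquad \|\mathsf P\|\lesssim1,\qquad\|\mathsf E\|\lesssim\tau^{1/6}.
\]
The coefficients of $\mathsf Sq$ are $\lesssim\|q\|_\cY$.
\end{proposition}

\begin{proof}
Let $\|q\|_\cY\leq1$.

\emph{Necks.} The region $\{r\leq4\rho\}$ of a bridge is a cylinder $\{|\sigma|\leq S\}$ with $S\leq s$. On a half bridge we first extend $q$ evenly across the edges. We solve
\[
 \cL_{\rm cat}h_1=q+q_{\rm a},
\]
where $q_{\rm a}$ is a source of kind (a), by separating angular modes.
\begin{itemize}
\item In mode $0$ take zero Cauchy data at $\sigma=0$. The homogeneous solutions are $\tanh\sigma$ and $\sigma\tanh\sigma-1$, so the solution is bounded by a power of $s$.
\item In each first mode choose the coefficient of the source so that the total right-hand side $\tilde q(\sigma)$ satisfies $\int_{-S}^S\tilde q\sech=0$. Then
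\[
 \sech\sigma\int_0^\sigma\cosh^2\sigma'\int_{-S}^{\sigma'}\tilde q(\sigma'')\sech\sigma''\,d\sigma''\,d\sigma'
\]
is a solution. It is bounded, because the inner integral is $O(e^{-|\sigma'|})$.
\item On the modes $n\geq2$ we have $n^2-2\sech^2\sigma\geq2$. So the Dirichlet problem is coercive, and its solution has $L^2$ norm $O(\sqrt s)$.
\end{itemize}
These operations commute with the reflection of a half bridge. Interior Schauder estimates give $h_1\lesssim1$ in $C^{2,\alpha}$ on the patches of $\{r\leq3\rho\}$. Put $\tilde h_1=\chi(r/2\rho)h_1$ on every bridge, and
\[
 q_1=q+q_{\rm a}-\cL_{\rm cat}\tilde h_1 .
\]
Then $\|q_1\|_\cY\lesssim1$, and $q_1$ vanishes on $\{r\leq2\rho\}$.

\emph{Sheets.} Regard $q_1$ as a function on $L+1$ copies of $D$, with the holes filled in. On each copy put
\[
 h_2(z)=\frac1{2\pi\mu(z)}\int_DG(z,p)\,\frac{q_1(p)}{\mu(p)\fr(p)^2}\,dp .
\]
By Lemma~\ref{lem:green}(1), $h_2$ satisfies the Neumann condition, and $\cL_0h_2$ is $q_1$ plus a source of kind (c). Each annulus $\{2\rho\leq r\leq R\}$ contributes $O(s^2)$ to the integral, and there are at most $1/R$ of them. On an end the density is $\lesssim|p|^{-3}$, which is integrable after inversion and has a bounded potential. With Schauder estimates we get $h_2\lesssim1$ in $C^{2,\alpha}$ on patches. The coefficients of the source are $\lesssim1$ as well.

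Subtract multiples $\lesssim1$ of the $\Theta_e$ from $h_2$, so that $h_2^\uparrow$ takes the same value $d_e$ at $p_e$ on both sheets joined by $e$. This adds sources of kind (b). Since $h_2$ solves the homogeneous equation on $\{r<2\rho\}$,
\[
 h_2^\uparrow-d_e\lesssim\rho'/\rho=\tau^{1/6}\qquad\text{on the patches of }\{\rho'\leq r\leq2\rho'\}.
\]

\emph{Assembly.} On the catenoid let $Z=\langle\partial_t,\n\rangle=\pm\tanh\sigma$, computed in the flat metric. It satisfies $\cL_{\rm cat}Z=0$, and $Z^\uparrow-1\lesssim\tau^{1/3}$ where $\rho'\leq r\leq2\rho'$. Define
\[
 \mathsf Pq=\tilde h_1+\bigl(1-\chi(r/\rho')\bigr)h_2+\chi(r/\rho')\,d_eZ ,
\]
and let $\mathsf Sq$ be the sum of the sources introduced above. The error $\mathsf Eq$ has three origins: $\cL-\cL_{\rm cat}$ applied to $\tilde h_1$ and $d_eZ$, $\cL-\cL_0$ applied to $h_2$, and the mismatch $h_2-d_eZ$ on $\{\rho'\leq r\leq2\rho'\}$. By Lemma~\ref{lem:estimates}(2), each is $\lesssim\tau^{1/6}$.
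\end{proof}

\section{The nonlinear problem and the forces}\label{sec:nonlinear}

\begin{proposition}\label{prop:projected}
There is $q\in\cY$ with $\|q\|_\cY\lesssim\tau^{4/3}$ such that $h=\mathsf Pq$ satisfies
\[
 \bH(h)=q_*+\mathsf Sq .
\]
The coefficients of $\mathsf Sq$, and $h$ in $C^2_{\rm loc}$, depend continuously on the configuration.
\end{proposition}

\begin{proof}
It suffices to solve
\[
 q=-q_0-\mathsf Eq-\bigl(\bH(\mathsf Pq)-\bH(0)-\cL\mathsf Pq\bigr).
\]
By Lemma~\ref{lem:estimates} and Proposition~\ref{prop:linear}, the right-hand side maps the ball of radius $\tau^{13/10}$ to itself, with Lipschitz constant $\lesssim\tau^{1/6}$. Its unique fixed point has norm at most $2\|q_0\|_\cY$.

For continuity, take a convergent sequence of configurations. Identify their pregluings by diffeomorphisms that converge smoothly to the identity. A subsequence of the fixed points converges locally uniformly, with bounded H\"older norms. The maps $\mathsf P$, $\mathsf S$ and $\mathsf E$ are built from cutoffs, explicit integrals and uniquely solvable Dirichlet problems, all of which pass to the limit. So the limit is a fixed point in the same ball, and uniqueness gives the claim.
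\end{proof}

For a Killing field $X$ and a compact domain in $\mathsf M_h$, the divergence theorem gives
\begin{equation}\label{eq:killing}
 \int_{\partial}\langle X,\text{outward conormal}\rangle=\int H\,\langle X,\text{unit normal}\rangle .
\end{equation}
We call the left-hand side the \emph{flux}. Let $\mathrm F_e$ be the flux out of the part $\{r\leq R/2\}$ of the bridge $e$. For a full bridge we use the two horizontal translations. For a half bridge we use the rotation $\partial_\theta$. It is tangent to $\Sph$, so the free edges do not contribute.

\begin{lemma}\label{lem:flux}
\begin{enumerate}[nosep]
\item $\mathrm F_e=0$ if and only if the source of kind \textup{(a)} on $e$ vanishes.
\item If $|\cH_e|\leq\tau^{5/4}$, then $\mathrm F_e+2\pi\iota_ea_e\cF_e\lesssim\tau^{9/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $\{r\leq R/2\}$ the only source is of kind (a). On its support, $\mathsf M_h$ rescaled by $\hat a$ is $o(1)$-close to the catenoid. There $H\,dA$ is $(|p_e|+o(1))\,\bH\,d\sigma\,d\phi$. The normal components of the Killing fields are, up to $o(1)$ and a rotation, $\sech\sigma\cos\phi$ and $\sech\sigma\sin\phi$; at a half bridge only the second occurs. So by~\eqref{eq:killing}, $\mathrm F_e$ is an invertible matrix applied to the coefficients of the source.

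(2) Near the two cuts, the sheets are graphs $t=f$ with $f-u_k/\mu\lesssim\tau^{5/4}$ in $C^1$. Write $u_k=\pm a_e\log|z-p_e|+U$.

At a full bridge the sheets are also Cartesian graphs, with the same error relative to $u_k$. For a Cartesian graph of a function $f$, the horizontal flux through a closed curve with unit normal $\mathsf n$ is
\[
 \oint\Bigl(\mathsf n+\tfrac12|Df|^2\mathsf n-(\partial_{\mathsf n}f)Df+O(|Df|^4)\Bigr).
\]
The first term integrates to zero. Replacing $f$ by $u_k$ in the quadratic terms costs $\lesssim\tau\cdot\tau^{5/4}$. As $u_k$ is harmonic, the curve may then be shrunk to $p_e$, which gives $\mp2\pi a_e\nabla U(p_e)$. Adding the two sheets gives $-2\pi a_e\cF_e$.

At a half bridge, the area integrand in the coordinates $(\varrho,\theta)$ is
\[
 e^{2\varrho}\bigl(\cos^2f\,(1+f_\varrho^2)+f_\theta^2\bigr)^{1/2}.
\]
Up to quartic terms, the flux of $\partial_\theta$ is therefore the flux of the current
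\[
 e^{2\varrho}\Bigl[\Bigl(1+\tfrac12(|Df|^2-f^2)\Bigr)\partial_\theta-f_\theta\,Df\Bigr].
\]
Its zeroth-order term has no flux through the half circle. So we may again replace $f$ by $u_k/\mu$, at a cost $\lesssim\tau^{9/4}$. For this function the current is divergence free and tangent to $\{\varrho=0\}$, and we may shrink the half circle.

Split $f$ into its even and odd parts in $\theta-\arg p_e$. The odd part is smooth. The even part has gradient $\pm a_e\mathsf n/r+O(|\log r|)$. By symmetry only the cross term contributes, and it tends to $\mp\pi a_e\partial_\theta U(p_e)$. Adding the two sheets gives $-\pi a_e\cF_e$.
\end{proof}

\begin{theorem}\label{thm:gluing}
Let $\cP$ be a compact family of admissible configurations, with fixed bridges and continuously varying parameters. For small $\tau$ there is a continuous map $\cE$ on $\cP$, with components at most $\tau^{6/5}$, such that $\mathsf M_h$ is minimal whenever $\cR=\cE$.
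\end{theorem}

\begin{proof}
We define the three groups of components of $\cE$.
\begin{itemize}[nosep]
\item The height component at $e$ is the coefficient of $\cL_0\Theta_e$ in $\mathsf Sq$.
\item Let $(b_k)$ be the coefficients of kind (c) in $\mathsf Sq$, and $b_*$ their mean. The moment component is $(b_*-b_k)_k$.
\item On the closed set where all $|\cH_e|\leq\tau^{5/4}$, the force component at $e\neq e_0$ is $\cF_e+\mathrm F_e/(2\pi\iota_ea_e)$.
\end{itemize}
The first two are $\lesssim\tau^{4/3}$, hence at most $\tau^{5/4}$. The third is $\lesssim\tau^{5/4}$ by Lemma~\ref{lem:flux}(2), hence at most $\tau^{6/5}$. Extend it continuously to $\cP$ with the same bound.

Suppose that $\cR=\cE$. Then $|\cH_e|\leq\tau^{5/4}$ for all $e$, and $\bH(h)$ contains no source of kind (b). Also $\mathrm F_e=0$ for $e\neq e_0$. By Lemma~\ref{lem:flux}(1), at most two sources remain: the one of kind (a) on $e_0$, and, in the interior case, one of kind (c) with the same coefficient $b_*$ on all sheets.

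In the interior case apply~\eqref{eq:killing} to the whole surface and to the three rotations. The fluxes vanish. The vertical rotation pairs with the source on $e_0$ to a nonzero constant plus $o(1)$, and with the sources of kind (c) to $o(1)$. The horizontal rotations have a bounded pairing with the source on $e_0$. On the sheets their normal components are $o(1)$-close to linear functions. By Green's formula and $\kappa'(1)=-2$,
\[
 \int_D\Ree(\bar b_*\psi)\Ree(\bar b'z)=-2\pi\Ree(\bar b_*b')\qquad(b'\in\C).
\]
So the $3\times3$ matrix of pairings is $o(1)$-close to a bounded block triangular matrix with uniformly invertible diagonal blocks. Both sources vanish.

In the exterior case, sheet $k$ is a minimal Cartesian graph over $\{|z|\geq4\}$. Its height is $f=\tau sc_k\log|z|+O(1)$, with $|z||Df|+|z|^2|D^2f|$ bounded. The minimal surface equation gives $\Delta f=O(|z|^{-4})$. Hence
\begin{equation}\label{eq:end}
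 f=\tau sc_k\log|z|+\text{const}+O(|z|^{-1}),
\end{equation}
with the corresponding estimate for the gradient. So the flux of $\partial_\theta$ through large circles tends to zero, and~\eqref{eq:killing} removes the source on $e_0$.
\end{proof}

\section{Embeddedness and the proof of the main theorems}\label{sec:proof}

\begin{lemma}\label{lem:embedded}
If the configuration is ordered and $\cR=\cE$, then $\mathsf M_h$ is a free-boundary minimal surface in the sense of the introduction. Its boundary graph is the graph of the word formed by the levels of the half bridges, read around the circle. If it has genus $\gamma$ and $b$ boundary curves, then
\begin{equation}\label{eq:euler}
 2-2\gamma-b=L+1-\#\{\text{half bridges}\}-2\,\#\{\text{full bridges}\}.
\end{equation}
\end{lemma}

\begin{proof}
The surface is minimal and orthogonal to $\Sph$, hence smooth by elliptic regularity. It is connected because every level has a bridge.

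Outside the disks $\{r\leq2\rho\}$ of their own bridges, the sheets are graphs within $\lesssim\tau^{5/4}$ of the functions $u_k/\mu$. This error is $o(R\tau)$, so consecutive sheets are separated by at least $R\tau/8$ there.

Over such a disk, the bridge is a catenoid displaced by $\lesssim\tau^{4/3}$ in the scaled $C^1$ norm, and this is $o(\hat a)$. Its core is a small perturbation of a compact embedded piece. Its two tails are graphs separated by at least $\hat a$. So the bridge is embedded. Up to $o(R\tau)$, its heights lie between those of its two boundary circles. Every other sheet is a graph over the disk with oscillation $o(R\tau)$, so it misses the bridge by the order on the circle $r=2\rho$. The disks of distinct bridges are disjoint. Hence $\mathsf M_h$ is embedded.

On $\Sph$ the sheets trace ordered horizontal strands. A half bridge of level $j$ replaces arcs of strands $j-1$ and $j$ by two catenaries, and this is the letter $\sh_j$. Finally, after capping the ends each sheet is a disk. A half bridge attaches a band and a full bridge attaches a tube, which gives~\eqref{eq:euler}.
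\end{proof}

\paragraph{The letter of a cluster.} Consider a cluster of type $k$ and an index $j\leq k$. Take the rings of levels $2,\dots,j$ real and the others not real. The radii increase with the level, so the half bridges of the cluster spell
\[
 \sh_j\sh_{j-1}\cdots\sh_2\sh_1\sh_2\cdots\sh_{j-1}\sh_j .
\]
By (W1) this is isotopic to $\sh_j$. Thus \emph{a cluster of type $k$ can be made to spell any letter $\sh_j$ with $j\leq k$}.

Whether or not it is real, a ring of $K$ points contributes $-K$ to~\eqref{eq:euler}. For $M$ clusters we get
\begin{equation}\label{eq:genus}
 2\gamma=M+\sum_{\text{rings}}K-L+1-b .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ball}]
By Lemma~\ref{lem:word}, $T$ is the graph of a word $\mathsf w$ of even length $|\mathsf w|$ on strands $2,\dots,L$, for some $L\geq3$. It uses only the letters $\sh_3,\dots,\sh_L$.

In Proposition~\ref{prop:int} take $p\geq|\mathsf w|$ large and even. Then $P$ is even and $P\geq2p_1+|\mathsf w|$. So we can choose the sequence $k_1,\dots,k_P$ such that its first $|\mathsf w|$ entries equal $L$ and type $1$ occurs only in odd positions.

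Replace the $M=mP$ points of the skeleton by clusters. Let the first $|\mathsf w|$ clusters spell $\mathsf w$. Let each later cluster $\nu$ spell $\sh_1$ if $\nu$ is odd and $\sh_2$ if $\nu$ is even. This is possible because clusters of type $1$ have odd $\nu$. The total word is $\mathsf w(\sh_1\sh_2)^n$ with $n\geq1$. Move (W1) reduces it to $\mathsf w\sh_1\sh_2$, and two moves (W2) reduce this to $\mathsf w$. So its graph is $T$.

Let $\cP$ be the family of Theorem~\ref{thm:finite}, and let $\cE$ be the map that Theorem~\ref{thm:gluing} assigns to it. By Theorem~\ref{thm:finite} the equation $\cR=\cE$ has an ordered solution. By Lemma~\ref{lem:embedded} we obtain a free-boundary minimal surface in $\Ball$ with boundary graph $T$.

It remains to vary the genus. The number $Q$ of rings is a fixed positive multiple of $m$. Each $K$ is an arbitrary even integer in $[s^N,2s^N]$, and raising one of them by $2$ raises $\gamma$ by $1$. By~\eqref{eq:genus}, for each large $m$ we obtain every integer $\gamma$ between $(\frac12+o(1))Qs^N$ and $(1+o(1))Qs^N$. Since $s/m$ converges, the intervals for consecutive values of $m$ overlap. They cover all large integers.
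\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exterior}]
Put $L=\ell-1\geq2$. By Lemma~\ref{lem:word}, $T$ is the graph of a nonempty word $\mathsf w$ on $\ell$ strands. Take the skeleton of Proposition~\ref{prop:ext} with $M=|\mathsf w|$, and let its clusters spell $\mathsf w$. As before, we obtain a free-boundary minimal surface in $\Ext$ with boundary graph $T$. All $c_k$ are nonzero, so by~\eqref{eq:end} its $\ell$ ends are parallel and catenoidal. Their curvature is $O(|z|^{-2})$, so the total curvature is finite. Here $Q=M(L-1)\geq1$ is fixed and $s$ takes all large values. By~\eqref{eq:genus}, all large genera occur.
\end{proof}

\section{Remarks and questions}\label{sec:remarks}

\paragraph{Area.} In Theorem~\ref{thm:ball} the number of sheets is $2b+2$ or $2b+3$. As the genus grows, the surfaces converge as varifolds to the equatorial disk with this multiplicity. In particular, a given tree is realized in all large genera with uniformly bounded area.

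\paragraph{Small genus.} By Theorem~\ref{thm:ball} every tree has a least genus in which it occurs in $\Ball$. By~\cite{KKMS,KusnerMcGrath}, this genus is zero exactly for stars.

\begin{question}
Is the least genus unbounded over all trees? Is it bounded above by a linear function of $b$? If a tree occurs in genus $\gamma$, does it also occur in genus $\gamma+1$?
\end{question}

\paragraph{Few ends.} In Theorem~\ref{thm:exterior} the condition $\ell\geq2b$ is used only in Lemma~\ref{lem:word}. The same proof realizes the graph of any nonempty word on $\ell\geq3$ strands. It would be interesting to know whether any other tree can occur with $\ell$ ends.

\end{document}
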